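\documentclass[12pt]{amsart}
\usepackage[mathcal]{eucal}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathcal T}
\newcommand{\Sm}{\mathcal S}
\newcommand{\U}{\mathcal U}
\newcommand{\OO}{\mathcal O}
\newcommand{\I}{\mathrm i}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\title[Eigenvalues of intertwining operators]
{Quantum Teichm\"uller spaces and the\\ eigenvalues of intertwining operators}
\author{Claude}
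\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The quantum Teichm\"uller space at an $N$-th root of unity attaches to a
pseudo-Anosov map an intertwining operator, a product of Kashaev's
$6j$-symbols. We determine all its leading eigenvalues as $N\to\infty$ when
the mapping torus is layered by regular ideal tetrahedra, a case which
occurs in every genus. The eigenvalues grow at the rate of the hyperbolic
volume. After rescaling they converge, along subsequences, to products of
multipliers of the map at its hyperbolic fixed point with eigenvalues of an
intertwining operator at the modular dual root of unity. This is a form of
the Volume Conjecture and of quantum modularity for the operator itself.
\end{abstract}

\maketitle

\section{Introduction}

Kashaev's Volume Conjecture \cite{Kashaev97,MM} predicts that certain
invariants of links, built from cyclic $6j$-symbols, grow at the rate of the
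hyperbolic volume. Bai \cite{Bai} identified these $6j$-symbols with the
intertwining operators attached to a diagonal exchange by the quantum
Teichm\"uller space of Chekhov--Fock \cite{CF} and Kashaev \cite{Kashaev98}.
A diffeomorphism $\phi$ of a punctured surface $S$ is a composition of
diagonal exchanges, so it gives rise to an operator $\Lambda_N$ at each odd
level $N$. Bonahon--Liu \cite{BL} showed that this operator, up to conjugacy
and scalars, is an invariant of $\phi$ and of the representation used to
define it; see also \cite{BBL}.

Later work has concentrated on the trace. Baseilhac--Benedetti \cite{BB}
related it to the quantum hyperbolic invariants of the mapping torus
$M_\phi$, and Bonahon--Wong--Yang \cite{BWY1} conjectured that its growth
gives the volume of $M_\phi$. For the figure-eight knot complement the
growth is computed in \cite{BWY2,PW,BBA}. Garoufalidis--Yu \cite{GY} placed
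the conjecture within Zagier's quantum modularity \cite{Zagier}. The trace is
however only one function of the eigenvalues, and its leading terms can
cancel \cite[\S2]{BWY1}. In this paper we study the eigenvalues themselves.
We know of no earlier determination of their asymptotics, even for the
figure-eight knot.

Let $S$ have genus $g$ and $p\geq1$ punctures, with $d=3g+p-3\geq 1$. Fix an
integer $a\geq1$. For $N$ odd and prime to $a$, put
$$
q=e^{\pi\I a/N},\qquad \wt q=e^{-\pi\I N/a}.
$$
The root of unity in \cite{BWY1} is the case $a=2$. We call $\phi$
\emph{regular} if it is given by a sequence of diagonal exchanges for which
every edge of the layered triangulation of $M_\phi$ has valence $6$. All the
tetrahedra are then regular, and the hyperbolic structure gives a fixed point
$x$ of $\phi$ in shear coordinates. The \emph{multipliers} of $\phi$ are the
$2d$ eigenvalues of its derivative at $x$, along the symplectic leaf.

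The operator $\Lambda_N$ intertwines an irreducible representation $\rho_N$
of the Chekhov--Fock algebra $\T^q_\lambda$ with $\rho_N\circ\Phi^q$, where
$\Phi^q$ is the action of $\phi$. It has size $N^d$ and is normalized by
$|\det\Lambda_N|=1$. The representations $\rho_N$ lie over a
$\phi$-invariant holonomy $y$, which is arbitrary and need not be $x$. We ask
them to be \emph{admissible}, which means that their puncture weights and
central charge converge to those of $x$. Precise definitions are in
\S\ref{sec:QTS}.

We prove the following.

\begin{thm}\label{thm:main}
Let $\phi$ be regular and let $(\rho_N)$ be admissible, with holonomy $y$.
Then $d$ of the multipliers, say $\mu_1,\dots,\mu_d$, have modulus less than
$1$, and the others are their inverses. Put
$$
\wh\Lambda_N=\exp\Big(-\frac{N}{2\pi a}\vol(M_\phi)\Big)\,\Lambda_N .
$$
Every infinite set of levels $N$ contains a sequence along which $\wt q$ is
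constant and the following holds.
\begin{enumerate}
\item[1.] There are a representation $\wt\rho$ of $\T^{\wt q}_\lambda$ on a
space $E$ of dimension $2^ga^d$, with $\wt\rho(X_i^a)=(-1)^ay_i$, and an
invertible operator $B$ on $E$ such that
$\wt\rho\circ\Phi^{\wt q}=B\,\wt\rho\,B^{-1}$.
\item[2.] The eigenvalues of $\wh\Lambda_N$ converge in $\C^*$, with
multiplicities, to the numbers
$$
b\,\mu_1^{\nu_1}\cdots\mu_d^{\nu_d},\qquad
b\in\operatorname{Spec}B,\quad \nu\in\Z_{\geq0}^d .
$$
\item[3.] For every $r\geq1$,
$$
\Tr\wh\Lambda_N^{\,r}\longrightarrow
\frac{\Tr B^r}{(1-\mu_1^r)\cdots(1-\mu_d^r)} .
$$
\end{enumerate}
\end{thm}

Convergence in $\C^*$ means the following. If a closed disk in $\C^*$ has no
limit value on its boundary, it eventually contains as many eigenvalues as
limit values. Nothing is assumed about the character variety of $M_\phi$.

\begin{cor}\label{cor:main}
Under the same hypotheses, the following hold.
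\begin{enumerate}
\item[1.] The spectral radius of $\Lambda_N$ lies between two positive
constant multiples of $\exp\big(N\vol(M_\phi)/2\pi a\big)$.
\item[2.] If $g=0$, then $\wt\rho$ is irreducible and $B$ is a scalar
multiple of its intertwining operator. If $a$ is odd, then $B$ is the tensor
product of the intertwining operator of an irreducible representation at
$\wt q$ with a matrix of size $2^g$.
\item[3.] For any $2^ga^d$ consecutive positive integers $r$, the largest of
the numbers $|\Tr\wh\Lambda_N^{\,r}|$ is bounded away from $0$ and $\infty$
for large $N$.
\end{enumerate}
\end{cor}

Thus the spectral radius always detects the volume. The trace detects it
with a nonzero leading coefficient exactly when the fixed size matrix $B$ has
nonzero trace. In genus $0$ the leading spectrum at level $N$ is determined,
up to one scalar, by hyperbolic geometry and by the spectrum at level $a$. If
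moreover $a=1$, the eigenvalues divided by the largest one converge to the
monomials $\mu^\nu$, and no subsequence is needed. For the figure-eight knot
we have $d=1$ and $\mu_1=(5-\sqrt{21})/2$, so the limiting spectrum consists
of $2a$ geometric progressions with this ratio.

One would like to have Theorem~\ref{thm:main} for all pseudo-Anosov maps. We
do not prove this, and the general conjecture of \cite{BWY1} is not settled
here. Remark~\ref{rem:general} describes the obstacle.

The proof starts from a fact also exploited in \cite{BWY2}: the modulus of the
cyclic quantum dilogarithm peaks at the regular tetrahedron. We show that a
product of these operators concentrates every vector near $x$. Near $x$ the
Chekhov--Fock algebra splits into a Heisenberg algebra and a commuting copy of
the algebra at $\wt q$, in the manner of Faddeev's modular double
\cite{Faddeev}. The limit operator is then diagonalized by creation operators.
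This last step is the usual one for the oscillator semigroup \cite{Howe} and
for quadratic differential operators \cite{HPS}.

\section{The cyclic quantum dilogarithm}
\label{sec:dilog}

We use throughout the notation
$$
\tau=N/a,\qquad M=\lfloor\tau\rfloor,\qquad
\epsilon=\sqrt{2\pi/\tau},\qquad \omega=e^{\pi\I/3},
$$
so that $q^2=e^{\I\epsilon^2}$ and $\wt q=e^{-\pi\I\tau}$. Constants never
depend on $N$.

\subsection{Its modulus}

Fix $y\in\C-\{0,-1\}$ and let $Z=\{\xi:(-1)^a\xi^N=y\}$. Multiplication by
$q^2$ permutes $Z$ cyclically, and $\prod_{\xi\in Z}(1+q\xi)=1+y$. Let $u$ be
the principal $N$-th root of $1+y$. The \emph{cyclic quantum dilogarithm}
\cite{FK} is a function $\psi:Z\to\C^*$ with
\begin{equation}\label{eq:psi}
\psi(q^2\xi)=\frac{u}{1+q\xi}\,\psi(\xi),\qquad
\prod_{\xi\in Z}|\psi(\xi)|=1 .
\end{equation}
For $j$ odd and $\xi\in Z$ we have $(q^j\xi^{\pm1})^N=y^{\pm1}$. Factoring
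$1+w^N$ then gives
\begin{equation}\label{eq:away}
|1+q^j\xi^{\pm1}|\geq c/N .
\end{equation}

Let $\Cl(s)=\sum_{k\geq1}k^{-2}\sin ks$, so that
$\Cl'(s)=-\log|1-e^{\I s}|$. Modulo $2\pi$ this function has a unique maximum,
at $s=\pi/3$, and the maximum is nondegenerate. Its value $v_3$ is the volume
of the regular ideal tetrahedron. Put $\Gamma_N=\exp(\tau v_3/2\pi)$.

\begin{lem}\label{lem:modulus}
There is a constant $C$ such that, for all $\xi\in Z$,
$$
C^{-1}e^{-CN|\xi+\omega|^2}\leq|\psi(\xi)|/\Gamma_N
\leq Ce^{-N|\xi+\omega|^2/C}.
$$
\end{lem}

\begin{proof}
Put $h=\epsilon^2$ and write $-q\xi=e^{\I s-\eta}$ with $s,\eta$ real. Then
$\eta=O(h)$ and
$$
\log|1+q\xi|=-\frac\eta2+\frac12\log\Big(4\sin^2\frac s2+4\sinh^2\frac\eta2\Big).
$$
Compare this with the mean of $-\Cl'$ on $[s-h/2,s+h/2]$. The endpoints of
this interval are arguments of $-\xi$ and $-q^2\xi$. If $s$ is at distance
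$\delta\geq h$ from $2\pi\Z$, the two numbers differ by $O(h+h^2/\delta^2)$.
If $\delta<h$, both equal $\log h+O(1)$, by (\ref{eq:away}). As $\xi$ runs
over $Z$, the points $s$ are equally spaced modulo $2\pi$, so the sum of all
the errors is $O(1)$. Since $\log|u|=O(1/N)$, equation (\ref{eq:psi}) gives
$$
\log|\psi(\xi)|=h^{-1}\Cl(\arg(-\xi))+c_N+O(1)
$$
uniformly on $Z$, for some constant $c_N$. Average over $Z$, using
$\sum_{j=1}^{N}\Cl(s+2\pi j/N)=\Cl(Ns)/N$. This gives $c_N=O(1)$. The lemma
follows, because $v_3-\Cl(\pi/3+s)$ is comparable to $s^2$ for $|s|\leq\pi$.
\end{proof}

\subsection{The product over a full turn}

\begin{lem}\label{lem:turn}
Let $s\in\{1,2\}$. Uniformly for $w$ in a compact subset of the strip
$|\operatorname{Im}w|<\pi$,
$$
\prod_{j=1}^{sM}(1+q^{2j-1}e^w)=\big(1+O(\tau^{-1})\big)\,
(1+e^w)^{s(M-\tau)}\prod_{j=1}^{s}(1+\wt q^{\,2j-1}e^{\tau w}),
$$
where the power of $1+e^w$ is the principal one.
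\end{lem}

\begin{proof}
Faddeev's quantum dilogarithm \cite{Faddeev}, \cite[App.~A]{AK}, is a
meromorphic function $G$ with
$$
\frac{G(w-\pi\I/\tau)}{G(w+\pi\I/\tau)}=1+e^w,\qquad
\frac{G(w-\pi\I)}{G(w+\pi\I)}=1+e^{\tau w}.
$$
In the notation of \cite{AK}, $G(w)=\Phi_{\mathsf b}(w/2\pi\mathsf b)$ with
$\mathsf b^2=1/\tau$. Its integral representation gives
$\log G(w)=\frac{\tau}{2\pi\I}\operatorname{Li}_2(-e^w)+O(\tau^{-1})$,
uniformly on compact subsets of the strip.

Put $w'=w+2\pi\I(M-\tau)/\tau$. For $s=1$ the product equals
$$
\frac{G(w)}{G(w'+2\pi\I)}=\big(1+e^{\tau(w'+\pi\I)}\big)\frac{G(w)}{G(w')} .
$$
Here $e^{\tau(w'+\pi\I)}=\wt q\,e^{\tau w}$, and the last quotient is
$(1+e^w)^{M-\tau}(1+O(\tau^{-1}))$. For $s=2$, apply this to $w$ and to $w'$.
We have $e^{w'}=q^{2M}e^w$ and $e^{\tau w'}=\wt q^{\,2}e^{\tau w}$, which gives
the formula.
\end{proof}

\section{The quantum Teichm\"uller space}
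\label{sec:QTS}

\subsection{The Chekhov--Fock algebra and its representations}
\label{subsec:CF}

Let $\lambda$ be an ideal triangulation of $S$, with $n$ edges. The algebra
$\T^q_\lambda$ has generators $X_1^{\pm1},\dots,X_n^{\pm1}$ and relations
$X_iX_j=q^{2\sigma_{ij}}X_jX_i$. We regard $\sigma$ as an antisymmetric form on
$\Z^n$, with kernel $K$. The Weyl ordered monomials satisfy
$X^\alpha X^\beta=q^{\sigma(\alpha,\beta)}X^{\alpha+\beta}$.

We need the following results of \cite{BL}. The lattice $\Z^n$ has a basis
made of a basis of $K$ and of $d$ mutually orthogonal pairs
$\alpha_i,\beta_i$ with $\sigma(\alpha_i,\beta_i)=\delta_i$. Exactly $g$ of
the $\delta_i$ equal $2$, and the others equal $1$. A basis of $K$ is given by
$(1,\dots,1)$ and by the vectors counting the ends of edges at each puncture
but one. The corresponding monomials are preserved by coordinate changes. An
irreducible representation $\rho$ is determined by the scalars $\rho(X_i^N)$
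and $\rho(X^\kappa)$, $\kappa\in K$, and all compatible values occur. Its
\emph{holonomy} is the point $y$ with $y_i=(-1)^a\rho(X_i^N)$. When $a$ is odd,
the substitution $X_i\mapsto-X_i$ passes from $q$ to the $N$-th root of unity
$-q$ used in \cite{BL}, and it respects coordinate changes.

Explicitly, $\rho$ acts on $V=\ell^2((\Z/N)^d)$ by
\begin{equation}\label{eq:model}
\rho(X^{\alpha_i})v(l)=z_i\,e^{2\pi\I l_i/N}v(l),\qquad
\rho(X^{\beta_i})v(l)=z_i'\,v(l-a\delta_ie_i).
\end{equation}
The numbers $z_i$, $z_i'$ can be multiplied by arbitrary $N$-th roots of unity
through a unitary change of basis. Each $\rho(X_i)$ is $|y_i|^{1/N}$ times a
unitary operator.

Let $\lambda'$ be obtained by exchanging the $k$-th edge, and suppose that
neither triangulation has a self-folded triangle. Then $|\sigma_{ik}|$ is the
number of sides of the square formed by the $i$-th edge. The coordinate change
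\cite{CF,Liu} sends $X_k'$ to $X_k^{-1}$, and $X_i'$ to $F_i(X_k)X_i$ for
$i\neq k$, where
$$
F_i(\xi)=\prod_{j=1}^{|\sigma_{ik}|}(1+q^{2j-1}\xi^{\pm1})^{\pm1}
$$
and $\pm$ is the sign of $\sigma_{ik}$. Define $m:\Z^n\to\Z^n$ by $me_k=-e_k$
and $me_i=e_i+\max(\sigma_{ki},0)e_k$. It carries $\sigma'$ to $\sigma$. The
classical coordinate change, at $q=1$, is
\begin{equation}\label{eq:classical}
x'^{\,\alpha}=x^{m\alpha}(1+x_k)^{-\sigma(e_k,m\alpha)} .
\end{equation}
If $y_k\neq-1$, composing $\rho$ with the coordinate change gives a
representation of $\T^q_{\lambda'}$, whose holonomy is obtained from $y$ by
(\ref{eq:classical}).

\subsection{Regular diffeomorphisms}
\label{subsec:regular}

Let $\phi$ be an orientation preserving diffeomorphism. Choose triangulations
$\lambda=\lambda_0,\lambda_1,\dots,\lambda_\ell=\phi(\lambda)$ without
self-folded triangles, each obtained from the previous one by a diagonal
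exchange. Extend the sequence by $\lambda_{j+\ell}=\phi(\lambda_j)$. We say
that $\phi$ is \emph{regular} if the sequence can be chosen so that every edge
is eventually removed, and is a side of an exchanged square exactly four times
between its creation and its removal. Sides are counted with multiplicity. We
fix such a sequence, and an integer $r_0$ such that all edges of $\lambda$ are
removed within $r_0\ell$ steps.

Each exchange contributes an ideal tetrahedron to $M_\phi$, and six tetrahedra
meet around each edge. Making them all regular gives the complete hyperbolic
metric. Hence $\phi$ is pseudo-Anosov and $\vol(M_\phi)=\ell v_3$.

If the $i$-th edge of $\lambda_j$ has so far been a side $s$ times, put
$$
\theta_i^{(j)}=(2-s)\pi/3,\qquad x_i^{(j)}=e^{\I\theta_i^{(j)}}.
$$
An edge about to be removed has $x_k=-\omega$, and
$1+x_k=(1+x_k^{-1})^{-1}=\omega^{-1}$. So the points $x^{(j)}$ are related by
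(\ref{eq:classical}), and $x=x^{(0)}$ is a fixed point of $\phi$. Up to the
orientation convention, it gives the shear-bend coordinates of the fiber in
the hyperbolic manifold $M_\phi$.

The map $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ is regular
on the once-punctured torus and on the four-punctured sphere; see
\cite{Gueritaud} for the triangulations. Given a finite cover of either
surface, some power of this map lifts, and the lift is regular because the
exchanges lift and valences do not change. This gives examples in every genus,
with arbitrarily many punctures.

\subsection{Intertwining operators}
\label{subsec:IO}

Let $\Phi^q$ be the composition of the $\ell$ coordinate changes with the
isomorphism $\T^q_\lambda\to\T^q_{\lambda_\ell}$ induced by $\phi$. An
\emph{invariant holonomy} is a point $y\in(\C^*)^n$ for which the $\ell$
transformations (\ref{eq:classical}) are successively defined in $(\C^*)^n$
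and lead back to $y$. A sequence $(\rho_N)$ of irreducible representations with
holonomy $y$ is \emph{admissible} if $\rho_N\circ\Phi^q\cong\rho_N$ and
\begin{equation}\label{eq:adm}
\rho_N(X^\kappa)=x^\kappa+O(1/N)\qquad\text{for each }\kappa\in K .
\end{equation}
The \emph{intertwining operator} is defined, up to a phase, by
$\rho_N\circ\Phi^q=\Lambda_N\,\rho_N\,\Lambda_N^{-1}$ and $|\det\Lambda_N|=1$.

Condition (\ref{eq:adm}) plays the role of the parity condition in \cite{BBA}.
If $\phi$ fixes a puncture, it can be met for every $y$. Indeed $\phi$ then
permutes a basis of $K$. For $\kappa$ in this basis we may take
$\rho_N(X^\kappa)$ to be an allowed $N$-th root nearest to $x^\kappa$, making
the same choice along each orbit.

We now drop the index $N$ and factor $\Lambda$. Put $\rho^0=\rho$. Suppose
that $\rho^{j-1}$ is defined and that the $j$-th step exchanges the $k$-th
edge. Let $\psi$ and $u$ be as in (\ref{eq:psi}), for the $k$-th coordinate of
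the holonomy of $\rho^{j-1}$, and define
$$
L_j=\psi\big(\rho^{j-1}(X_k)\big),\qquad
\rho^j(X^\alpha)=u^{-\sigma(e_k,m\alpha)}\rho^{j-1}(X^{m\alpha}).
$$
When dealing with one step, we write $L=L_j$, $X_i=\rho^{j-1}(X_i)$ and
$X_i'=\rho^j(X_i)$. If $X_kY=q^{2s}YX_k$, then
$LYL^{-1}=Y\psi(q^{2s}X_k)\psi(X_k)^{-1}$. By (\ref{eq:psi}) this gives
\begin{equation}\label{eq:egorov}
LX_k'=X_k^{-1}L,\qquad LX_i'=F_i(X_k)X_iL\quad(i\neq k).
\end{equation}
All eigenvalues of $X_k$ have the same multiplicity, so $|\det L_j|=1$.

Each $\rho^j$ is irreducible, and its generators are $1+O(1/N)$ times unitary
operators. By (\ref{eq:classical}) it satisfies (\ref{eq:adm}) with respect to
$x^{(j)}$. After the identification given by $\phi$, we have
$\rho^\ell=W\rho^0W^{-1}$ for some $W$. The operator $W^*W$ commutes with
$\rho^0$, so we may take $W$ unitary. With $\wh L_j=L_j/\Gamma_N$ we obtain
\begin{equation}\label{eq:factor}
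\wh\Lambda=\wh L_1\wh L_2\cdots\wh L_\ell\,W .
\end{equation}
By Lemma~\ref{lem:modulus}, all the factors have bounded norm.

\section{Concentration at the hyperbolic point}
\label{sec:conc}

For the representation $\rho^j$ and for $\alpha\in\Z^n$, consider the normal
operators
$$
A(\alpha)=\frac1{\I\epsilon}
\Big(\frac{\rho^j(X^\alpha)}{(x^{(j)})^\alpha}-1\Big),\qquad A_i=A(e_i).
$$
A \emph{word} is a product $A_{i_1}\cdots A_{i_s}$, possibly empty. We have
$A(\alpha)=\sum_iR_iA_i+R_0$, where the $R_i$ are Laurent polynomials of
bounded degree with bounded coefficients. Also
$A_iX^\beta=X^\beta(q^{2\sigma(e_i,\beta)}A_i+O(\epsilon))$. Hence any product
of operators $A(\alpha)$ is a sum of words multiplied on the left by bounded
operators. The same holds with any basis of $\Z^n$ in place of the $e_i$.

Consider one step, and mark with a prime the operators belonging to $\rho^j$.
Let $c_i$ be the value of $\xi F_i'(\xi)/F_i(\xi)$ at $q=1$ and $\xi=x_k$.

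\begin{lem}\label{lem:words}
For every word $w$ we have $w\wh L=\sum_{w'}R_{w'}w'$, where the $R_{w'}$ are
bounded operators and the $w'$ are subwords of $w$, written in the $A_i'$, that
do not contain $A_k'$. Moreover, for $i\neq k$,
\begin{equation}\label{eq:linear}
A_i\wh L=\big(\wh L+O(\epsilon)\big)A_i'-c_iA_k\wh L+O(\epsilon),
\qquad \wh LA_k'=-A_k\wh L+O(\epsilon).
\end{equation}
\end{lem}

\begin{proof}
Let $\OO_\nu$ be the set of sequences, indexed by $N$, of rational functions
$h$ with two properties. First, $|h(\xi)|\leq C(\epsilon+|\xi-x_k|)^\nu$ on
some fixed disk around $x_k$. Second, $h$ is bounded by a power of $N$ on the
spectrum of $X_k$. Since $x_k=-\omega$, Lemma~\ref{lem:modulus} gives
\begin{equation}\label{eq:order}
\|\wh L\,h(X_k)\|=O(\epsilon^\nu)\qquad\text{for }h\in\OO_\nu .
\end{equation}
Clearly $\OO_\nu\OO_{\nu'}\subset\OO_{\nu+\nu'}$. Let $h\in\OO_\nu$ and
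$h^\sharp(\xi)=h(q^{2s}\xi)$ with $s$ fixed. Cauchy's estimate, on a disk of
radius comparable to $\epsilon+|\xi-x_k|$, shows that
$h^\sharp-h\in\OO_{\nu+1}$.

Put $T_i=X_i/x_i$ and $T_i'=X_i'/x_i'$. For $i\neq k$, equation
(\ref{eq:egorov}) reads
$$
T_iL=L\,g_i(X_k)\,T_i',\qquad g_i=\frac{x_i'}{x_iF_i}.
$$
By (\ref{eq:away}) and Taylor's formula, $g_i-1+c_i(\xi/x_k-1)$ lies in
$\OO_2$. In particular $g_i-1\in\OO_1$. For $i=k$, the operator $T_k-1$
commutes with $L$ and is a function of $X_k$ lying in $\OO_1$. These facts and
(\ref{eq:order}) give (\ref{eq:linear}).

For a longer word, move $L$ to the left through
$(T_{i_1}-1)\cdots(T_{i_s}-1)$. Then expand from right to left, using
$$
\big(g_i(X_k)T_i'-1\big)h(X_k)
=(g_ih^\sharp)(X_k)\,(T_i'-1)+(g_ih^\sharp-h)(X_k).
$$
If $h\in\OO_\nu$, then $g_ih^\sharp\in\OO_\nu$ and
$g_ih^\sharp-h\in\OO_{\nu+1}$. The result is a sum of terms, each equal to
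$Lh(X_k)$ times $s'$ factors $T_i'-1$ with $i\neq k$, where
$h\in\OO_{s-s'}$. Divide by $\Gamma_N(\I\epsilon)^s$ and apply
(\ref{eq:order}).
\end{proof}

\begin{prop}\label{prop:compact}
For every word $w$, the operators $w\wh\Lambda^{r_0}$ are bounded. For every
$s$ there is a constant $C_s$ such that the $j$-th singular value of
$\wh\Lambda^{r_0}$, and the modulus of the $j$-th largest eigenvalue of
$\wh\Lambda$, are at most $C_sj^{-s}$.
\end{prop}

\begin{proof}
Move $w$ through the factors of $\wh\Lambda^{r_0}$ by Lemma~\ref{lem:words}. A
letter disappears when its edge is removed, and no new letter appears. At the
end only the empty word remains. This proves the first assertion.

For $R\geq1$ let $\Pi_\alpha$ be the spectral projection of $A(\alpha)$ for the
disk of radius $R$, and put $Q=\prod_i\Pi_{\alpha_i}\Pi_{\beta_i}$. In the
$i$-th tensor factor of (\ref{eq:model}), the two projections have rank
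$O(\epsilon RN)$. The two eigenbases have all their inner products of modulus
$N^{-1/2}$. So the product of the two projections has Hilbert--Schmidt norm
$O(R)$, and the singular values of $Q$ satisfy $s_j(Q)\leq CR^dj^{-1/2}$.

By the first assertion, $\|(1-\Pi_\alpha)\wh\Lambda^{r_0}\|=O(R^{-s})$ for
every $s$. Telescoping gives
$\|(1-Q^s)\wh\Lambda^{r_0}\|=O(R^{-s})$. Since $s_{sj}(Q^s)\leq s_j(Q)^s$,
$$
s_{sj}(\wh\Lambda^{r_0})\leq C_s\big((R^dj^{-1/2})^s+R^{-s}\big).
$$
Take $R=j^{1/4d}$. As $s$ is arbitrary, this proves the bound on singular
values. The bound on eigenvalues follows from Weyl's inequality
$|\lambda_1\cdots\lambda_j|\leq s_1\cdots s_j$, applied to
$\wh\Lambda^{r_0}$.
\end{proof}

\section{An action of the Heisenberg algebra on the limit space}
\label{sec:Heis}

Fix a nonprincipal ultrafilter $\U$ on the set of levels. All limits are now
taken along $\U$. The numbers $\wt q$ and $\tau-M$ take finitely many values,
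so we may assume that they are constant. Let $\mathcal V$ be the Hilbert space
of bounded sequences $(v_N)$, $v_N\in V$, modulo those that tend to $0$. A
bounded sequence of operators defines an operator on $\mathcal V$, which we
denote by the same letter.

A sequence is \emph{smooth at stage} $j$ if $wv_N$ is bounded for every word
$w$ of $\rho^j$. Let $\Sm_j\subset\mathcal V$ consist of the classes of such
sequences. Define $P(\alpha)$ on $\Sm_j$ as the limit of $A(\alpha)$. This is
well defined, because $\|Av\|^2\leq\|A^2v\|\,\|v\|$ for a normal operator $A$.
On $\Sm_j$ the operator $\rho^j(X^\alpha)$ tends to the scalar
$(x^{(j)})^\alpha$. It follows that $P(\alpha)$ is additive in $\alpha$, and we
extend it linearly to $\C^n$.

\begin{prop}\label{prop:model}
There are a Hermitian space $E$ of dimension $2^ga^d$ and an isometry from
$\Sm_j$ to the space of $E$-valued Schwartz functions on $\R^d$, with the $L^2$
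norm, under which
$$
P(\alpha_i)=t_i,\qquad P(\beta_i)=\I\delta_i\,\partial/\partial t_i,\qquad
P(\kappa)=0\quad(\kappa\in K).
$$
In particular $[P(\alpha),P(\beta)]=-\I\sigma(\alpha,\beta)$.
\end{prop}

\begin{proof}
We have $A(\kappa)=O(\epsilon)$ by (\ref{eq:adm}). Use the model
(\ref{eq:model}), with $z_i$ and $z_i'$ within $O(1/N)$ of the values of the
corresponding monomials at $x^{(j)}$. Let $E$ be the space of functions on
$\prod_i\Z/a\delta_i$. Represent $l\in(\Z/N)^d$ by integers with $|l_i|<N/2$,
and let $[l]$ be the class of this representative in
$\prod_i\Z/a\delta_i$. To a Schwartz function $f$ associate
$$
v_N(l)=\Big(\prod_i\delta_i\epsilon\Big)^{1/2}f_{[l]}(\epsilon l/a).
$$
Within one class, the points $t=\epsilon l/a$ form a grid of mesh
$\delta_i\epsilon$ in the $i$-th direction. Hence $\|v_N\|\to\|f\|$. Up to terms
$O(\epsilon)$ and factors $1+O(\epsilon^2)$, the operator $A(\alpha_i)$ is
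multiplication by $(e^{\I\epsilon t_i}-1)/\I\epsilon$, and $A(\beta_i)$ is the
difference quotient $(f(t-\delta_i\epsilon e_i)-f(t))/\I\epsilon$. The entries
near $|l_i|=N/2$ are smaller than any power of $\epsilon$. So $(v_N)$ is smooth
and the stated formulas hold.

Conversely, let $(v_N)$ be smooth. On each class, interpolate it by a step
function on the corresponding grid. The function $|e^{\I\epsilon t}-1|/\epsilon$
is comparable to $|t|$ for $|\epsilon t|\leq\pi$. Therefore all moments of these
step functions, and of their iterated difference quotients, are bounded in
$L^2$. By the Kolmogorov--Riesz theorem they have a limit $f$ in $L^2$. All the
functions $t^\nu\partial^{\nu'}f$ are in $L^2$, so $f$ is a Schwartz function.
The sequence associated to $f$ has the same class as $(v_N)$.
\end{proof}

For the $j$-th step, let $D_j$ be the pull-back of logarithmic differentials
under (\ref{eq:classical}), at the point $x^{(j-1)}$. Since
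$x_k/(1+x_k)=\bar\omega$,
\begin{equation}\label{eq:D}
D_j\alpha=m\alpha-\bar\omega\,\sigma(e_k,m\alpha)\,e_k .
\end{equation}
Equivalently, $D_je_k=-e_k$ and $D_je_i=e_i+c_ie_k$. Let $D$ be the composition
of $D_1\cdots D_\ell$ with the relabeling given by $\phi$. It preserves
$\sigma$, and so acts on the symplectic space $\Omega=\C^n/(K\otimes\C)$. This
is the cotangent space of the leaf through $x$. The eigenvalues of $D$ on
$\Omega$ are the multipliers.

\begin{prop}\label{prop:limit}
The operator $\wh\Lambda$ maps $\Sm_0$ injectively to itself, and
$$
\wh\Lambda\,P(\alpha)=P(D\alpha)\,\wh\Lambda\qquad\text{on }\Sm_0 .
$$
Moreover $\wh\Lambda^{r_0}$ is compact on $\mathcal V$, with image in $\Sm_0$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:words}, $\wh L_j$ maps $\Sm_j$ to $\Sm_{j-1}$ and satisfies
$\wh L_jP(\alpha)=P(D_j\alpha)\wh L_j$. A nonzero $v\in\Sm_j$ has a nonzero
spectral component in $|A_k'|\leq R$, for some $R$. On this spectral subspace
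$\wh L_j$ is bounded below, by Lemma~\ref{lem:modulus}. So $\wh L_jv\neq0$. The
unitary $W$ maps $\Sm_0$ to $\Sm_\ell$ and relabels the $P(e_i)$. The first
assertion now follows from (\ref{eq:factor}), and the second from
Proposition~\ref{prop:compact}.
\end{proof}

\section{The representation at the dual root of unity}
\label{sec:dual}

At stage $j$, define a bounded invertible operator on $\mathcal V$ by
$$
\wt X_i=\lim\ e^{\I(\tau-M)\theta_i^{(j)}}\rho^j(X_i)^M .
$$

\begin{prop}\label{prop:dual}
The operators $\wt X_i$ preserve $\Sm_j$ and commute there with all
$P(\alpha)$. They define a representation $\wt\rho^{\,j}$ of
$\T^{\wt q}_{\lambda_j}$ on $\Sm_j$, in which $(-1)^a\wt X_i^a$ is the $i$-th
coordinate of the holonomy of $\rho^j$. On $\Sm_0$ we have
$$
\wh\Lambda\ \wt\rho^{\,0}(X)=(\wt\rho^{\,0}\circ\Phi^{\wt q})(X)\ \wh\Lambda
\qquad\text{for all }X\in\T^{\wt q}_\lambda .
$$
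\end{prop}

\begin{proof}
Since $q^{2M}=1+O(\epsilon^2)$, we have
$A_{i'}X_i^M=X_i^M\big((1+O(\epsilon^2))A_{i'}+O(\epsilon)\big)$. This proves
the first sentence. Next,
$$
M^2/\tau=2M-\tau+(\tau-M)^2/\tau ,
$$
so $q^{2M^2}\to\wt q^{\,2}$. This gives the defining relations of
$\T^{\wt q}_{\lambda_j}$. The integer $N-aM$ is bounded, and $X_i$ tends to
$x_i$ on $\Sm_j$. Hence $\wt X_i^a$ is the scalar $X_i^N$. For the same reason
$\wt X_i$ agrees on $\Sm_j$ with the limit of $\exp(\tau\log X_i)$, where $\log$
is the principal branch. Here we use $|\theta_i^{(j)}|<\pi$.

Consider one step. Let $\wt F_i$ be $F_i$ with $q$ replaced by $\wt q$. We have
$\prod_{j=1}^a(1+\wt q^{\,2j-1}\wt X_k^{\pm1})=1+y_k^{\pm1}$, where $y_k$ is
the holonomy of the exchanged edge. So $\wt F_i(\wt X_k)$ is defined and is a
polynomial in $\wt X_k$. Since $\theta_k'=-\theta_k$, we have
$\wt X_k'=\wt X_k^{-1}$, and this operator commutes with $\wh L$. For
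$i\neq k$, put $s=|\sigma_{ik}|$. Iterating (\ref{eq:egorov}) gives
$$
\wh L\,X_i'^{\,M}
=\prod_{j=1}^{sM}(1+q^{2j-1}X_k^{\pm1})^{\pm1}\ X_i^M\,\wh L .
$$
Apply this to a smooth sequence, and project onto the spectral subspace
$|A_k|\leq R$. On this subspace Lemma~\ref{lem:turn} applies, with $w$ close to
$\mp2\pi\I/3$. It shows that the product tends to
$e^{\I s(\tau-M)\pi/3}\,\wt F_i(\wt X_k)$. Now let $R\to\infty$. Since
$\theta_i'=\theta_i-s\pi/3$, the phases cancel, and
$$
\wh L\,\wt X_i'=\wt F_i(\wt X_k)\,\wt X_i\,\wh L\qquad\text{on }\Sm_j .
$$
These are the coordinate change formulas at $\wt q$. They transform the scalars
$(-1)^a\wt X_i^a$ by (\ref{eq:classical}), so they can be composed along the
whole sequence. The proposition follows from (\ref{eq:factor}).
\end{proof}

\section{The multipliers, the dual intertwining operator, and the eigenvalues}
\label{sec:proof}

Define a Hermitian form on $\Omega$ by
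$$
H(\alpha)=-\I\sigma(\alpha,\bar\alpha)=[P(\alpha),P(\alpha)^*].
$$
Hyperbolicity of the fixed point of a pseudo-Anosov map is a classical theme
\cite{McMullen,Kapovich}. We need the following version with signs.

\begin{lem}\label{lem:positive}
No multiplier has modulus $1$. The stable and unstable subspaces $\Omega^s$ and
$\Omega^u$ of $D$ are complementary Lagrangians. The form $H$ is negative
definite on $\Omega^s$ and positive definite on $\Omega^u$.
\end{lem}

\begin{proof}
Formula (\ref{eq:D}) and $\omega-\bar\omega=\I\sqrt3$ give
$$
H(D_j\alpha)=H(\alpha)+\sqrt3\,|\sigma(e_k,D_j\alpha)|^2 .
$$
Hence $H(D\alpha)\geq H(\alpha)$. Suppose that $H(D^{r_0}\alpha)=H(\alpha)$.
Let $\gamma_{r_0\ell},\dots,\gamma_0$ be the successive images of $\alpha$, so
that $\gamma_{j-1}=D_j\gamma_j$ and $\gamma_0=D^{r_0}\alpha$. At each step
$\sigma(e_k,\gamma_{j-1})=0$. Therefore $\gamma_{j-1}=m\gamma_j$, and
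$\sigma(e_i,\gamma_j)=\sigma(e_i,\gamma_{j-1})$ for $i\neq k$. Follow each edge
of $\lambda$ until it is removed. We find that $\sigma(e_i,\gamma_0)=0$ for all
$i$, so $\alpha=0$ in $\Omega$.

Thus $H(D^{r_0}\alpha)>H(\alpha)$ for $\alpha\neq0$. This excludes eigenvalues
of modulus $1$. Since $D$ is symplectic, $\Omega^s$ and $\Omega^u$ are
complementary Lagrangians. On $\Omega^s$ we have $H(D^r\alpha)\to0$ as
$r\to+\infty$, and on $\Omega^u$ the same holds as $r\to-\infty$. This gives
the signs.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The statement on the multipliers follows from Lemma~\ref{lem:positive}. Choose
$\U$ containing the given infinite set of levels.

Since $\Omega^u$ is a positive Lagrangian, the operators $P(\alpha)$ with
$\alpha\in\Omega^u$ annihilate exactly one line of scalar Schwartz functions.
This line is spanned by a Gaussian $f_0$; see \cite[Ch.~4]{Folland}. By
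Proposition~\ref{prop:model}, their common kernel in $\Sm_0$ is $f_0\otimes E$.
By Proposition~\ref{prop:limit}, $\wh\Lambda$ maps this kernel injectively to
itself. So
$$
\wh\Lambda(f_0\otimes e)=f_0\otimes Be
$$
with $B$ invertible. By Proposition~\ref{prop:dual}, $\wt\rho^{\,0}$ also
preserves $f_0\otimes E$. Its restriction $\wt\rho$ satisfies assertion~1.

The operators $P(\beta)$ with $\beta\in\Omega^s$ commute with each other.
Applying them to $f_0\otimes E$ identifies
$\operatorname{Sym}(\Omega^s)\otimes E$ with the space $\mathcal P$ of
$E$-valued polynomials multiplied by $f_0$. This space is dense in $\Sm_0$. By
Proposition~\ref{prop:limit}, $\wh\Lambda$ acts on $\mathcal P$ as
$\operatorname{Sym}(D|_{\Omega^s})\otimes B$. Its eigenvalues on $\mathcal P$
are therefore the numbers $b\mu^\nu$, with the stated multiplicities.

We claim that $\wh\Lambda$ has no further nonzero spectrum on $\mathcal V$.
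Since $\wh\Lambda^{r_0}$ is compact, a nonzero spectral value is isolated and
has a Riesz projection $\Pi$ of finite rank. The image of $\Pi$ lies in that of
$\wh\Lambda^{r_0}$, hence in $\Sm_0$, hence in the closure of $\mathcal P$. So
the image of $\Pi$ is $\Pi(\mathcal P)$. But $\mathcal P$ is a sum of finite
dimensional invariant subspaces, so $\Pi(\mathcal P)\subset\mathcal P$. This
proves the claim, including the multiplicities.

Now return to finite $N$. Let $z$ lie outside the spectrum of $\wh\Lambda$ on
$\mathcal V$. Then $(z-\wh\Lambda_N)^{-1}$ is bounded along $\U$. Otherwise
there would be unit vectors with $(z-\wh\Lambda_N)v_N\to0$, and they would give
an eigenvector in $\mathcal V$. By compactness, the bound is uniform on any
circle that avoids the spectrum. Take such a circle, bounding a disk in $\C^*$.
The Riesz projections of the $\wh\Lambda_N$ for this circle are bounded, and
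they induce the Riesz projection of $\wh\Lambda$ on $\mathcal V$. The image of
the latter is the ultraproduct of the images of the former, so the ranks agree
along $\U$.

Thus the eigenvalues converge along $\U$. Countably many circles suffice to
express this convergence, so it also holds along a sequence of levels in the
given set. This is assertion~2. By Proposition~\ref{prop:compact}, the series
of the $r$-th powers of the eigenvalues converges uniformly in $N$. Summing the
geometric series $\sum_\nu b^r\mu^{r\nu}$ gives assertion~3.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Every sequence of levels has a subsequence along which the spectral radius of
$\wh\Lambda_N$ tends to that of an invertible matrix $B$. This proves
assertion~1.

The number $\wt q^{\,2}$ is a primitive $a$-th root of unity. If $g=0$, all
$\delta_i$ equal $1$, so every irreducible representation of
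$\T^{\wt q}_\lambda$ has dimension $a^d=\dim E$. Hence $\wt\rho$ is
irreducible. If $a$ is odd, the center of $\T^{\wt q}_\lambda$ is generated by
the $X_i^{\pm a}$ and the $X^\kappa$. These act on $E$ by scalars, since
$\wt\rho(X^\kappa)$ is a limit of multiples of $\rho_N(X^{M\kappa})$. So $E$ is
a sum of $2^g$ copies of one irreducible representation. In both cases
assertion~2 follows from Schur's lemma.

Finally, $\Tr B^r$ cannot vanish for $\dim E$ consecutive values of $r$.
Otherwise the Cayley--Hamilton theorem, together with the invertibility of $B$,
would make it vanish for $r=0$. Assertion~3 follows by passing to subsequences
as before.
\end{proof}

\begin{rem}
For the figure-eight knot, an exchange acts on the variations of the three
logarithmic coordinates by
$(\xi_1,\xi_2,\xi_3)\mapsto
(-\xi_1,\ \xi_2+2\bar\omega\xi_1,\ \xi_3+2\omega\xi_1)$.
The next exchange acts in the same way, with the roles of the first two
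coordinates interchanged. After relabeling the edges in the order $(3,1,2)$,
the composition has trace $1+4\omega\bar\omega=5$ on the plane
$\xi_1+\xi_2+\xi_3=0$. This gives the multiplier $(5-\sqrt{21})/2$ quoted in
the introduction.
\end{rem}

\begin{rem}\label{rem:general}
Regularity is what places the hyperbolic shape of each tetrahedron at the
maximum of $|\psi|$. For any other sequence of exchanges, the product of the
norms of the $L_j$ grows faster than the volume predicts. An extension of
Theorem~\ref{thm:main} would therefore have to control exponentially large
cancellations between the factors of (\ref{eq:factor}). The method of
\S\ref{sec:conc} does not do this.
\end{rem}

\end{document}
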